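\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dotsub}{\mathrel{\dot{<}}}
\newcommand{\dotnorm}{\mathrel{\dot{\lhd}}}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Special quotients without hyperbolicity]{The Malnormal Special Quotient Theorem without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We remove the hyperbolicity hypotheses from the Malnormal Special Quotient Theorem. If $G$ is virtually compact special and $\mc P$ is hyperbolically embedded in $G$, then a Dehn filling whose kernels lie in suitable finite-index subgroups is virtually compact special exactly when the filled peripheral subgroups are. We also prove Shepherd's conjecture on commanding convex subgroups, and a malnormal combination theorem for special groups which need not be hyperbolic.
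\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many applications of the special cube complexes of Haglund and Wise \cite{HW08} depend on being able to take quotients without losing specialness. The basic tool is Wise's \emph{Malnormal Special Quotient Theorem} (MSQT) \cite[Theorem 12.2]{Wise}. It says that a hyperbolic virtually special group remains virtually special when suitable finite-index subgroups of an almost malnormal collection of quasiconvex subgroups are killed. It underlies both Wise's Quasiconvex Hierarchy Theorem and Agol's proof of the Virtual Haken Conjecture \cite{Agol}.

The MSQT has been strengthened in two directions. Agol, Groves and Manning \cite[Theorem 2.7]{AGM} allow the filled peripheral subgroups to be infinite, provided that they are hyperbolic and virtually special; the ambient group is still hyperbolic. Einstein \cite[Theorem 2]{Ein}, following Wise's treatment of virtually abelian peripheral subgroups, allows the ambient group to be relatively hyperbolic, provided that the filled peripheral subgroups are finite. In both theorems the quotient is hyperbolic, which makes available the combination theorems of Hsu--Wise \cite{HsuWise} and Haglund--Wise \cite{HW12}. Much less has been known without hyperbolicity. Shepherd \cite[Conjecture 1.5]{She} conjectured that one consequence of the MSQT, concerning finite quotients, holds for all virtually special cubulated groups, and he proved a version for cyclic subgroups.

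In this paper we show that neither the group nor the filled peripheral subgroups need be hyperbolic or relatively hyperbolic (Theorem \ref{main}). For example, if $g$ is a rank-one element of a right-angled Artin group $A$, then $A/\langle\!\langle g^n\rangle\!\rangle$ is virtually compact special for all multiples $n$ of some $n_0>0$. The theorem goes beyond \cite{AGM,Ein} even for free groups, since the filled peripheral subgroups may be, say, $\bZ^3$ or $F_2\times F_2$. We prove Shepherd's conjecture on the way (Theorem \ref{command}), and deduce a combination theorem in Section \ref{s:comb}.

The proof does not use Agol's theorem, the combination theorems just mentioned, or any earlier form of the MSQT. Its main inputs are the separability of double cosets of convex subgroups, due to Reyes \cite{Reyes}, and Shepherd's theorem on trivial wall projections. In place of a hierarchy we build an improper action on a cube complex in which the peripheral subgroups fix disjoint finite subcomplexes. Such an action survives Dehn filling, and we make it proper afterwards by extending the hyperplanes of the filled peripheral subgroups.

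\section{Outline}

We write $B\dotsub A$ if $B$ is a finite-index subgroup of $A$, and $B\dotnorm A$ if it is also normal, as in \cite{AGM}.

\begin{definition}
A nonpositively curved cube complex is \emph{directly special} if its hyperplanes are two-sided and do not self-intersect, self-osculate or inter-osculate. A group is \emph{compact special} if it is the fundamental group of a compact directly special cube complex. (Up to finite index this agrees with the other usual definitions \cite[Proposition 3.10]{HW08}.)

A \emph{virtually special cubulated group} is a group $G$ with a proper cocompact action on a CAT(0) cube complex $X$, such that some finite-index subgroup acts freely with directly special quotient. A subgroup is \emph{convex} if it acts cocompactly on a convex subcomplex of $X$.
\end{definition}

\begin{definition}
Let $\mc P=\{P_1,\dots,P_m\}$ be subgroups of $G$. The collection is \emph{malnormal} (\emph{almost malnormal}) if $P_i\cap gP_jg^{-1}$ is trivial (finite) unless $i=j$ and $g\in P_i$. Given $N_i\lhd P_i$, the \emph{filling} $G(N_1,\dots,N_m)$ is the quotient of $G$ by the normal closure of $\bigcup N_i$.
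\end{definition}

To state the main theorem without choosing a cubulation we use \emph{hyperbolically embedded} collections \cite{DGO}, which include the peripheral structures of relatively hyperbolic groups. We need only two facts about them.
\begin{itemize}
\item[(H1)] A hyperbolically embedded collection in a finitely generated group is almost malnormal \cite[Proposition 4.33]{DGO} and consists of Morse subgroups \cite[Theorem 2]{Sisto}. Morse subgroups are convex for every proper cocompact cubulation \cite[Proposition 4.2]{Gen}.
\item[(H2)] If the $N_i$ avoid a certain finite subset of $G\smallsetminus\{1\}$, then the $P_i/N_i$ inject into $G(N_1,\dots,N_m)$ and are hyperbolically embedded there \cite[Theorem 7.19]{DGO}.
\end{itemize}

\begin{theorem}[Main Theorem]\label{main}
Let $G$ be virtually compact special, and let $\{P_1,\dots,P_m\}$ be hyperbolically embedded in $G$. There are subgroups $\dot P_i\dotnorm P_i$ such that every filling $\bar G=G(N_1,\dots,N_m)$ with $N_i\le\dot P_i$ for all $i$ has the following properties.
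\begin{enumerate}
\item $\bar G$ is virtually compact special if and only if every $P_i/N_i$ is.
\item $\bar G$ is residually finite if and only if every $P_i/N_i$ is.
\end{enumerate}
\end{theorem}

The condition $N_i\le\dot P_i$ cannot be weakened to the avoidance of a finite set, by the examples of Lubotzky, Manning and Wilton \cite{LMW}. In a virtually special cubulated group the theorem covers every almost malnormal collection of convex subgroups, since such a collection is hyperbolically embedded by Lemma \ref{peripheral} and \cite[Section 4 and Theorem 6.31]{Gen}.

The first step is Shepherd's conjecture. A more precise form is proved in Section \ref{s:command}.

\begin{theorem}[Commanding]\label{command}
Let $\{P_1,\dots,P_m\}$ be an almost malnormal collection of convex subgroups of a virtually special cubulated group $G$. There are $\dot P_i\dotnorm P_i$ such that, for any $N_i\dotnorm P_i$ with $N_i\le\dot P_i$, some $G^*\dotnorm G$ satisfies $G^*\cap P_i=N_i$ for all $i$.
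\end{theorem}

The remaining steps concern a variant of the relatively geometric actions of Einstein and Groves \cite{EG}. A hyperplane \emph{touches} a convex subcomplex $Q$ if it is dual to an edge with a vertex in $Q$. It \emph{osculates} $Q$ if it touches $Q$ without crossing it.

\begin{definition}
A cocompact action of $\Gamma$ on a CAT(0) cube complex $C$ is \emph{cored} if it comes with an invariant family of pairwise disjoint finite convex subcomplexes, the \emph{cores}, such that every vertex lies in a core, the stabilizer $\Gamma_Q$ of a core $Q$ fixes $Q$ pointwise, and every cube lying in no core has trivial stabilizer.

A subgroup $\Gamma^*\dotnorm\Gamma$ is \emph{clean} if $\Gamma^*\backslash C$ is directly special and
\begin{itemize}
\item[$(\star)$] whenever hyperplanes $h,h'$ touch a core $Q$ and some $\Gamma^*$--translate of $h'$ equals (respectively crosses) $h$, so does some $\Gamma^*_Q$--translate.
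\end{itemize}
The action has \emph{enough clean subgroups} if, given subgroups $B_Q\dotsub\Gamma_Q$ for finitely many cores $Q$, some clean $\Gamma^*$ has $\Gamma^*_Q\le B_Q$ for each of them.
\end{definition}

\begin{remark}\label{cleanremark}
Let $\Gamma^*$ be clean and let $K^*$ be generated by all the $\Gamma^*_Q$. The quotient of a simply connected complex by a group generated by elements with fixed points is simply connected \cite{Arm}. Hence $K^*\backslash C$ is the universal cover of $\Gamma^*\backslash C$, and it makes $\Gamma/K^*$ a virtually special cubulated group. Every finite-index subgroup of $\Gamma^*$ containing $K^*$ again has directly special quotient and satisfies $(\star)$.
\end{remark}

\begin{theorem}[Relative Cubulation]\label{relcub}
Let $G$ be a torsion-free virtually special cubulated group and $\mc P$ a finite malnormal collection of nontrivial convex subgroups. Some $G'\dotnorm G$ has a cored action on a complex $C$ such that:
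\begin{enumerate}
\item $Q\mapsto G'_Q$ is a bijection from the cores with nontrivial stabilizer to the subgroups $G'\cap gPg^{-1}$, for $g\in G$ and $P\in\mc P$;
\item the stabilizers of the hyperplanes of $C$ are convex subgroups of $G$; and
\item if $h$ osculates a core $Q$, then no $G'$--translate of $h$ crosses $Q$.
\end{enumerate}
\end{theorem}

These properties pass to finite-index subgroups of $G'$.

\begin{theorem}[Filling]\label{filling}
For any action of $G'$ on $C$ as in Theorem \ref{relcub} there is $\dot G\dotnorm G'$ with the following property. Let $N_Q\le\dot G_Q$ be subgroups with $N_{gQ}=gN_Qg^{-1}$ for all $g\in G'$, and let $K$ be the group they generate. Then $K\backslash C$ is CAT(0). If each $N_Q$ has finite index in $G'_Q$, then some clean $G^*\dotnorm G'$ has $G^*_Q=N_Q$ for all $Q$.
\end{theorem}

\begin{theorem}[Blow-up]\label{blowup}
If $\Gamma$ has a cored action with enough clean subgroups and virtually compact special core stabilizers, then $\Gamma$ is virtually compact special.
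\end{theorem}

These three theorems are proved in Sections \ref{s:relcub}, \ref{s:filling} and \ref{s:blowup}. In Section \ref{s:main} we combine them. The first gives an action of a finite-index subgroup $G'$, the second shows that the action of $G'/K$ on $K\backslash C$ has enough clean subgroups, and the third then applies to $G'/K$.

\subsection{Conventions}
Distances, paths and geodesics are combinatorial, and $N(H)$ is the carrier of a hyperplane $H$. Cochains have coefficients in $\bZ/2$, with coboundary $\delta$. We use the following standard facts about CAT(0) cube complexes without comment; see \cite{Gen,Hag08,HW08}.

A convex subcomplex $Z$ has a nearest-point projection $\pi_Z$. The hyperplanes separating $\pi_Z(x)$ from $\pi_Z(y)$ are those which cross $Z$ and separate $x$ from $y$; their number is written $d_Z(x,y)$. The hyperplanes separating $x$ from $\pi_Z(x)$ are those separating $x$ from $Z$. If $Y$ is also convex, then $d(Y,Z)$ is the number of hyperplanes separating $Y$ from $Z$, the set $\pi_Z(Y)$ is convex, and $\pi_Z(Y)=Y\cap Z$ when the latter is nonempty. Finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property). A local isometry from a connected complex to a CAT(0) cube complex is an embedding with convex image.

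For a proper cocompact action, a subgroup commensurable with a convex subgroup is convex. If $S$ and $S'$ act cocompactly on convex subcomplexes $Y$ and $Y'$, then $S\cap S'$ acts cocompactly on $\pi_Y(Y')$, and each metric neighborhood of $Y$ lies in an $S$--cocompact convex subcomplex.

\section{Convex subgroups}

\subsection{Separability}

\begin{theorem}\label{sep}
Let $G$ act properly and cocompactly on a CAT(0) cube complex $X$.
\begin{enumerate}
\item \cite[Theorem A.1]{Reyes} If the action is virtually special and $S,S'$ are convex, then every double coset $SgS'$ is separable.
\item \cite[Theorem 9.19]{HW08} If the action is free, hyperplane stabilizers are separable, and so are the products $\Stab(H)\Stab(H')$ for crossing hyperplanes $H,H'$, then the action is virtually special.
\item \cite[Sections 3 and 4]{HW08} If the action is virtually special, then some $G_0\dotsub G$ embeds in a right-angled Coxeter group, with $X$ equivariantly a convex subcomplex of the Davis complex.
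\end{enumerate}
\end{theorem}

By (1), a finite union of such double cosets which does not contain $1$ is disjoint from some $G'\dotnorm G$. In particular, suppose $S$ acts cocompactly on a convex subcomplex $Y$, and let $S_0\dotsub S$ and $L\ge0$. Then for some $G'\dotnorm G$, every $g\in G'$ with $d(Y,gY)\le L$ lies in $S_0$. We refer to all these statements as \emph{separability}.

In the rest of this section and the next two, $G$ is a virtually special cubulated group acting on $X$.

\subsection{Peripheral complexes}

\begin{lemma}\label{peripheral}
Let $\mc P$ be a finite almost malnormal collection of infinite convex subgroups. There are $D\ge1$ and a $G$--invariant family of convex subcomplexes $Z$, the \emph{peripheral complexes}, with the following properties.
\begin{enumerate}
\item $P_Z=\Stab(Z)$ acts cocompactly on $Z$, and $Z\mapsto P_Z$ is a bijection onto the conjugates of the members of $\mc P$.
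\item If $A$ is a halfspace missing $Z$, or a peripheral complex other than $Z$, then at most $D$ hyperplanes cross $\pi_Z(A)$. In particular $\pi_Z(A)$ has diameter at most $D$.
\item For some $G_0\dotnorm G$ and every $Z$, no $G_0$--translate of a hyperplane osculating $Z$ crosses $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P\in\mc P$ act cocompactly on a convex subcomplex $Z_0$. Take a torsion-free $G_1\dotsub G$ as in Theorem \ref{sep}(3), with $n_0$ orbits of vertices in $X$. Let $H$ be a hyperplane with $P\cap\Stab(H)$ infinite, and let $x_0,\dots,x_n$ be a shortest path from $Z_0$ to $N(H)$. Some $p\ne1$ in $P\cap G_1$ preserves each hyperplane separating $Z_0$ from $N(H)$, and so commutes with the reflections in them. If $x_l=gx_k$ with $k<l$ and $g\in G_1$, then $g$ is a product of these reflections, because the Coxeter group acts freely on vertices. So $g$ commutes with $p$, and $g\in P$ by almost malnormality. This is impossible, as $d(x_k,Z_0)\neq d(x_l,Z_0)$. Hence $n<n_0$.

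Let $Z$ be a $P$--cocompact convex subcomplex containing the $n_0$--neighborhood of $Z_0$. Its stabilizer contains $P$ with finite index, so equals $P$. Taking all translates, for all $P$, gives (1).

If $J$ osculates $Z$, then $P\cap\Stab(J)$ is finite by the choice of $Z$, so finitely many hyperplanes cross both $J$ and $Z$. There are finitely many $P$--orbits of such $J$. A convex subcomplex $A$ missing $Z$ is separated from $Z$ by some such $J$, and every hyperplane crossing $A$ and $Z$ crosses $J$. This proves (2) when $A$ misses $Z$. There are finitely many orbits of pairs of distinct intersecting peripheral complexes, and each pair has finite intersection, so (2) holds in general.

Finally, for $J$ osculating $Z$, the set of $g$ such that $gJ$ crosses $Z$ is a finite union of double cosets $Pg\Stab(J)$ not containing $1$. Separability gives (3).
\end{proof}

\subsection{Retractions}
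The next lemma restates work of Shepherd in the universal cover.

\begin{lemma}\label{retraction}
Suppose $G$ is torsion-free, and $P=\Stab(Z)$ acts cocompactly on the convex subcomplex $Z$. Let $\mc Y$ consist of finitely many $G$--orbits of convex subcomplexes, each cocompact under a subgroup which meets every conjugate of $P$ trivially. Then there are $G_1\dotsub G$, a retraction $\rho_*\co G_1\to P\cap G_1$, a $\rho_*$--equivariant map $\rho\co X^0\to Z^0$ and $r\ge1$ such that:
\begin{enumerate}
\item $\rho$ is $1$--Lipschitz and is the identity on $Z^0$;
\item each component of the preimage of a convex subcomplex is convex; and
\item $\rho(Y)$ has diameter at most $r$ for every $Y\in\mc Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Shepherd \cite[Theorem 1.7]{She} proves the following. Let $Y_1,Y_2\to M$ be local isometries of compact virtually special cube complexes, with $\pi_1Y_1$ meeting every conjugate of $\pi_1Y_2$ trivially. Then $M$ has a finite directly special cover in which all elevations $\hat Y_1,\hat Y_2$ are embedded, and every loop in $\hat Y_2$ made of edges parallel to edges of $\hat Y_1$ is null-homotopic.

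This conclusion passes to further finite covers. So there is $G_0\dotnorm G$ with directly special quotient and the following property. Color each edge of $X$ by the $G_0$--orbit of its hyperplane. Then for $Y\in\mc Y$, the edges of $Z$ whose colors occur in $Y$ form a graph whose components have diameter at most some fixed $r$.

Let $\rho$ be the lift of the canonical retraction \cite{HW08} for $(P\cap G_0)\backslash Z\to G_0\backslash X$, in the form given in \cite[Section 3]{She}. It is the identity on $Z$. When $x$ moves along an edge, $\rho(x)$ moves along the edge of $Z$ of the same color if there is one at $\rho(x)$, and otherwise stays still. This gives (1) and (3). Each square is mapped onto a square, an edge or a vertex by a coordinate projection. So preimages of convex subcomplexes are locally convex, which gives (2).
\end{proof}

\section{Commanding convex subgroups}\label{s:command}

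The retraction $\rho_*$ need not respect a normal subgroup of $P$ on the \emph{other} conjugates of $P$; compare the discussion following \cite[Theorem 1.7]{She}. We get around this by enlarging the target, so that the edges in any small ball of $Z$ generate a finite group.

\subsection{An enlargement of $P$}
For a simplicial graph $A$, let $W_A$ be the right-angled Coxeter group with generators $s_x$, and let $W_A^+$ be its subgroup of even elements.

\begin{lemma}\label{even}
Let $t_x$, for $x\in A^0$, be elements of a group $F$ with $(t_x^{-1}t_y)^2=1$ whenever $x,y$ are adjacent. Then $s_xs_y\mapsto t_x^{-1}t_y$, for $x,y\in A^0$, defines a homomorphism $W_A^+\to F$.
\end{lemma}
\begin{proof}
Let $s_x$ act on the right of $F\times\{0,1\}$ by $(f,0)\mapsto(ft_x^{-1},1)$ and $(f,1)\mapsto(ft_x,0)$. The Coxeter relations hold, and $s_xs_y$ acts on $F\times\{0\}$ as right multiplication by $t_x^{-1}t_y$.
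\end{proof}

\begin{lemma}\label{enlarge}
Let $P$ act on a simplicial graph $\Lambda$ with finitely many orbits of vertices, every nontrivial element moving every vertex a distance greater than $3$. Put
\[\Phi=\bigl\langle P,\ t_x\ (x\in\Lambda^0)\bigm| t_{px}=pt_x,\ (t_x^{-1}t_y)^2=1\text{ for adjacent }x,y\bigr\rangle.\]
Every $N\dotnorm P$ is the preimage of some $\Phi_N\dotnorm\Phi$.
\end{lemma}
\begin{proof}
We construct a finite group $F$, a homomorphism $P\to F$ with kernel $N$, and elements $t_x\in F$ satisfying the relations. We start from $F=P/N$ and treat one orbit of vertices at a time.

Let $x$ lie in a new orbit, and let $A$ be the subgraph induced on those neighbors of $x$ which have already been treated. If $A$ is empty, put $t_x=1$. Otherwise let $\alpha\co W_A^+\to F$ be given by Lemma \ref{even}, and choose $W_0\dotnorm W_A$ inside $\ker\alpha$. By the hypothesis on distances, the vertices of $A$ lie in distinct orbits, and two of them are adjacent if their orbits contain adjacent vertices. Put $F'=F\times W_A/W_0$. Map $P$ to $F\times1$, and replace $t_u$ by $(t_u,s_y)$ if $u\in Py$ with $y\in A$, and by $(t_u,1)$ otherwise. The old relations still hold, and the new homomorphism $W_A^+\to F'$ has kernel exactly $W_0$.

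We can therefore form the amalgam of finite groups
\[F'*_{W_A^+/W_0}(W_A/W_0).\]
In it $t_y^{-1}t_z=s_ys_z$ for $y,z\in A$, where now $s_y,s_z$ lie in the second factor. So $t_x:=t_ys_y$ does not depend on $y\in A$, and $(t_y^{-1}t_x)^2=1$. The amalgam is residually finite, and we take the new $F$ to be a finite quotient into which $F'$ injects. In either case, set $t_{px}=pt_x$.
\end{proof}

\subsection{Controlled finite quotients}

\begin{theorem}\label{control}
Let $P$ be an infinite almost malnormal convex subgroup of $G$. Let $\mc S$ be a finite set of convex subgroups, each having finite intersection with every conjugate of $P$, and let $E\subset G$ be finite. There is $\dot G\dotnorm G$ such that, for every $N\dotnorm P$ contained in $\dot G$, some $G_N\dotnorm G$ satisfies:
\begin{enumerate}
\item $G_N\cap P=N$;
\item $S\cap\dot G\le G_N$ for all $S\in\mc S$; and
\item $P\cap G_NSgS'=N(P\cap SgS')$ for all $S,S'\in\mc S$ and $g\in E$.
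\end{enumerate}
\end{theorem}
\begin{proof}
\textbf{Step 1: Setup.}
Apply Lemma \ref{peripheral} to $\{P\}$, obtaining $Z$ and $G_0$. We may assume $G_0$ acts freely with directly special quotient. Let $\mc J$ be the set of $G_0$--translates of hyperplanes osculating $Z$, and let $\mc J_1,\dots,\mc J_n$ be its $G_0$--orbits. Members of one orbit do not cross. When $X$ is cut along $\mc J$, each $G_0$--translate of $Z$ is a component.

Fix $z\in Z$, and for $S\in\mc S$ choose an $S$--cocompact convex subcomplex $Y_S\ni z$. Call the following subcomplexes \emph{small}: the carriers of members of $\mc J$, the $G$--translates of the $Y_S$, and the $G$--translates of $Z$ which are not $G_0$--translates. Lemma \ref{retraction}, applied to $G_0$ and the small subcomplexes, gives $G_1$, $\rho$ and $r$. Choose $\ell\geq0$ with $d(z,gz)\le\ell$ for $g\in E$, and put
\[s_i=1+2ir,\qquad R=2(s_n+2r+\ell).\]
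Choose $P_1\dotsub P\cap G_1$ whose nontrivial elements move every vertex of $Z$ more than $3R$, and replace $G_1$ by $\rho_*^{-1}(P_1)$. Let $\Lambda$ be the graph joining distinct vertices of $Z$ at distance at most $R$, and form $\Phi$ from $P_1$ and $\Lambda$. By Lemma \ref{enlarge} and residual finiteness, $P_1$ embeds in $\Phi$.

For $x\in Z$ and $s\le R/2$, let $L(x,s)\le\Phi$ be generated by the $t_y^{-1}t_{y'}$ with $y,y'$ in the ball $B$ of radius $s$ about $x$ in $Z$. It depends only on the $P_1$--orbit of $x$. Let $\epsilon\co\Phi\to(\bZ/2)^{P_1\backslash Z^0}$ kill $P_1$ and send $t_y$ to the basis vector of $P_1y$. By Lemma \ref{even}, $L(x,s)$ is a quotient of the even subgroup of $(\bZ/2)^B$. Since $B$ injects into $P_1\backslash Z^0$, the map $\epsilon$ is injective on the finite group $L(x,s)$.

\medskip\noindent\textbf{Step 2: A flat labeling.}
We label oriented edges of $X$ by elements of $\Phi$, opposite orientations having inverse labels. At stage $i$ the labeled edges will be those not dual to $\mc J_{i+1}\cup\dots\cup\mc J_n$, and:
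\begin{itemize}
\item the product of the labels around each fully labeled square is trivial;
\item the labeling is invariant under a finite-index subgroup of $G_1$;
\item the label of an edge at $x$ lies in $L(\rho(x),s_i)$.
\end{itemize}
At stage $0$, label an edge $(x,y)$ of a $G_1$--translate of $Z$ by $t_{\rho(x)}^{-1}t_{\rho(y)}$, and label every other edge not dual to $\mc J$ by $1$.

Suppose stage $i-1$ is invariant under $G'$. Cut the carriers of the members of $\mc J_i$ along $\mc J_{i+1}\cup\dots\cup\mc J_n$. Each resulting \emph{piece} is a convex subcomplex $V\times[0,1]$ whose sides $V\times0$ and $V\times1$ are labeled. Fix $v_0\in V=V\times 0$. These labels lie in the finite group $L=L(\rho(v_0),s_{i-1}+r)$. Let $\alpha_j(v)\in L$ be the product of the labels along a path from $(v_0,j)$ to $(v,j)$ in $V\times j$; this is well defined since $V$ is simply connected. Labeling $v\times[0,1]$ by $\alpha_0(v)^{-1}\alpha_1(v)$ satisfies the first and third conditions on the piece.

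The stabilizer of the piece in $G'$ is convex and preserves the two sides. The map $g\mapsto(\alpha_0(gv_0),\alpha_1(gv_0))$ is a homomorphism from it to $L\times L$. Its kernel is independent of $v_0$ and preserves the new labels. There are finitely many orbits of pieces, so by separability some $G''\dotnorm G'$ meets the stabilizer of every piece inside this kernel. Label one piece in each $G''$--orbit and translate. This completes stage $i$.

After stage $n$ the labeling is invariant under some $G_2\dotnorm G$ with $G_2\le G_1$. Since $X$ is simply connected, there is $\Psi\co X^0\to\Phi$ such that $\Psi(x)^{-1}\Psi(y)$ is the label of each edge $(x,y)$, and $\Psi(x)=t_x$ on $Z$. There is then a homomorphism $\psi\co G_2\to\Phi$ with $\Psi(gx)=\psi(g)\Psi(x)$.

\medskip\noindent\textbf{Step 3: The subgroups.}
Choose $\dot G\dotnorm G$ inside $\ker(\epsilon\psi)$. By separability we may also require that
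\begin{equation}\label{short}
p\in P,\quad d(z,pz)\le2r+\ell,\quad p\in\dot GSgS'\quad\Longrightarrow\quad p\in SgS'
\end{equation}
for $S,S'\in\mc S$ and $g\in E$. The product of the labels along a path from $x$ to $gx$ is $\Psi(x)^{-1}\psi(g)\Psi(x)$, and this has three consequences.
\begin{itemize}
\item[(a)] If $p\in P\cap\dot G$ then $\psi(p)=p$, and $\psi(gpg^{-1})$ is conjugate to $p$ for all $g\in G_1$.
\item[(b)] $\psi$ kills the stabilizer in $\dot G$ of each $G_0$--translate of $Z$ which is not a $G_1$--translate.
\item[(c)] $\psi$ kills the stabilizer in $\dot G$ of each small subcomplex. Indeed the image is conjugate into some $L(x,s_n+r)$, on which $\epsilon$ is injective.
\end{itemize}
Given $N$, take $\Phi_N$ from Lemma \ref{enlarge}, and let $G_N$ be the normal core in $G$ of $\dot G\cap\psi^{-1}(\Phi_N)$. The conjugate $gNg^{-1}$ depends only on $gZ$, so by (a)--(c) it is mapped into $\Phi_N$ for every $g\in G$. Thus $N\le G_N$. Now (1) follows from (a), and (2) from (c).

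For (3), the inclusion $\supseteq$ is clear. Let $p=ksgs'\in P$ with $k\in G_N$, $s\in S$ and $s'\in S'$, and put $u=\rho_*(k)\in P_1$. Join $kz$ to $ksz$ in $kY_S$, then to $ksgz$ by a geodesic, then to $pz$ in $ksgY_{S'}$. The $\rho$--image of this path stays within $2r+\ell$ of $\rho(kz)=uz$. Therefore $pz=uz'$ with $d(z,z')\le2r+\ell$, and
\[\Psi(kz)^{-1}\Psi(pz)=t_z^{-1}\psi(k)^{-1}u\,t_{z'}\in L(z,R/2).\]
This element has the same $\epsilon$--image as $t_z^{-1}t_{z'}\in L(z,R/2)$, so the two are equal. Hence $u=\psi(k)\in\Phi_N\cap P_1=N$. Finally $u^{-1}p\in SgS'$ by \eqref{short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{command}]
Apply Theorem \ref{control} to each infinite $P_i$, with $\mc S=\{P_j\mid j\ne i\}$. Let $\dot G\dotnorm G$ be torsion-free and contained in all the resulting subgroups. Put $\dot P_i=P_i\cap\dot G$, and let $G^*$ be the intersection of $\dot G$ with the groups $G_{N_i}$.
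\end{proof}

\section{A relative cubulation}\label{s:relcub}

In this section we prove Theorem \ref{relcub}.

\subsection{Walls}
Let $\Gamma$ act freely and cocompactly on a connected graph $\mc G$. A \emph{wall} is a nonconstant function $\chi\co\mc G^0\to\bZ/2$, with $\chi$ and $\chi+1$ regarded as the same wall. A \emph{carrier} for $\chi$ is a pair $(\Sigma,Y)$, where $Y$ is a connected subgraph containing the support of $\delta\chi$, and $\Sigma\le\Gamma$ preserves $\delta\chi$ and acts cocompactly on $Y$. Then $\Sigma\dotsub\Stab(\chi)$. We use the standard criterion for cocompactness of Sageev's dual cube complex; compare \cite{Sageev,HrW}.

\begin{lemma}\label{cocompact}
Take finitely many walls with carriers, and suppose that any finitely many pairwise intersecting translates of the carriers have a common vertex. Then $\Gamma$ acts cocompactly on the CAT(0) cube complex dual to the translates of the walls. Moreover, crossing walls have intersecting carriers.
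\end{lemma}
\begin{proof}
If $\chi,\chi'$ have disjoint carriers, normalize each to vanish on the carrier of the other. No edge leaves the proper subset $\{\chi=\chi'=1\}$, so it is empty and the walls do not cross. Thus the carriers of pairwise crossing walls have a common vertex. Each vertex lies in the carriers of boundedly many walls. So families of pairwise crossing walls have bounded size and fall into finitely many orbits, and the same follows for maximal cubes.
\end{proof}

Now let $G$ and $\mc P$ be as in Theorem \ref{relcub}, and take peripheral complexes from Lemma \ref{peripheral}. Passing to a finite-index normal subgroup, we assume that $G\backslash X$ is directly special and that Lemma \ref{peripheral}(3) holds with $G_0=G$.

\begin{definition}
A wall $\chi$ of $X$ \emph{avoids} the peripheral complex $Z$ if, for some $\chi(Z)\in\bZ/2$, the set $\{\chi\ne\chi(Z)\}$ has bounded projection to $Z$. It \emph{separates} $Z$ from $Z'$ if it avoids both and $\chi(Z)\neq\chi(Z')$.
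\end{definition}

The value $\chi(Z)$ is unique and is attained on $Z$, since $Z$ is unbounded. A hyperplane avoids every peripheral complex which it does not cross. Peripheral complexes which intersect need other walls to separate them.

\begin{lemma}\label{overlap}
If $Z\ne Z'$ have a common vertex $z$, then they are separated by a wall with a convex carrier containing $z$.
\end{lemma}
\begin{proof}
Let $\mc J$ be the set of translates of hyperplanes osculating $Z$, and apply Lemma \ref{retraction} to their carriers. Let $S$ be the ball of radius $2D+r$ about $z$ in $Z$, and let $B\subset Z$ be a finite convex subcomplex containing the $2$--neighborhood of $S$ in $Z$. Put $f=1_S\circ\rho$, and let $\mc J_0$ be the set of $J\in\mc J$ such that $f$ is constant on $N(J)$. Cut $\rho^{-1}(B)$ along $\mc J_0$ and let $Y$ be the component containing $B$. It is convex. Since $\ker\rho_*$ acts cocompactly on $\rho^{-1}(B)$, the stabilizer $\Sigma$ of $Y$ in $\ker\rho_*$ acts cocompactly on $Y$.

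If a square has an edge in $Y$ on which $\delta f\ne0$, then it maps into $B$ and neither of its hyperplanes is in $\mc J_0$, so it lies in $Y$. Hence the cochain equal to $\delta f$ on $Y$ and to $0$ elsewhere is a cocycle. It is $\delta\chi$ for a wall $\chi$ with carrier $(\Sigma,Y)$ and with $\chi=1_S$ on $Z$.

Suppose the $r$--ball in $Z$ about $x'=\pi_Z(x)$ is contained in $S$ or disjoint from $S$. If $x\neq x'$, a geodesic from $x'$ to $x$ starts by crossing a member of $\mc J_0$, so has no edge in $Y$. Thus $\chi(x)=1_S(x')$. In particular $\chi$ avoids $Z$, with $\chi(Z)=0$.

Now suppose $\pi_{Z'}(x)$ is outside the finite set $Z\cap Z'$. A hyperplane separating it from $Z$ crosses $Z'$, so $x$ lies in a halfspace which meets $Z'$ and misses $Z$. Then $d(\pi_Z(x),z)\le2D$ and $\chi(x)=1$. So $\chi$ avoids $Z'$, with $\chi(Z')=1$.
\end{proof}

\subsection{Saturating a wall}
We next make a wall periodic along each peripheral complex which it does not avoid. For a hyperplane this is close to the augmented hyperplanes of \cite[Section 5]{AGM}, which build on Wise's double-dot cover. Projections replace the hyperbolic geometry used there.

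Let $\chi_0$ have a convex carrier $(\Sigma,Y)$. If $Z$ misses $Y$, then $\chi_0$ is constant outside a halfspace which contains $Y$ and misses $Z$, so $\chi_0$ avoids $Z$. If $Z$ meets $Y$ and is avoided, then $\Sigma\cap P_Z$ preserves a nonempty bounded subset of $Z$, so it is trivial and $Y\cap Z$ is finite. Finitely many $\Sigma$--orbits of peripheral complexes meet $Y$. So there is $D_1$ such that
\[\operatorname{diam}\pi_Z\bigl(Y\cup\{\chi_0\ne\chi_0(Z)\}\bigr)\le D_1\quad\text{whenever $\chi_0$ avoids $Z$.}\]

Let $L\ge6D$. Choose $G_1\dotnorm G$ so that every $g\in G_1$ with $d(Y,gY)\le L$ lies in $\Sigma$. Each $G_1$--translate $Y'$ of $Y$ then carries a well-defined translate $\chi_{Y'}$ of $\chi_0$. Form a bipartite graph on these translates and the peripheral complexes, joining $Y'$ to $Z$ when $\chi_{Y'}$ does not avoid $Z$. Adjacent vertices are intersecting subcomplexes. Let $T$ be the component containing $Y$, and $U\subset X$ the union of the subcomplexes in $T$. The \emph{$L$--saturation} of $\chi_0$ is the wall $\chi$ with
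\[\delta\chi=\sum_{Y'\in T}\delta\chi_{Y'}.\]
The stabilizer $\Sigma_T$ of $T$ in $G_1$ preserves $\delta\chi$, is transitive on the $Y'\in T$, and contains $P_Z\cap G_1$ for each $Z\in T$. So it acts cocompactly on $U$, and $\chi$ does not avoid any $Z\in T$.

\begin{lemma}\label{branch}
Let $Z_1,Y_1,Z_2,Y_2,\dots$ be a finite path in $T$ without backtracking, and let $U'$ be the union of its terms after $Z_1$.
\begin{enumerate}
\item $\pi_{Z_1}(U')$ lies in the union of $Y_1$ and a connected subcomplex which meets $Y_1$ and is crossed by at most $2D$ hyperplanes. In particular it lies within $2D$ of $Y_1$.
\item If $Z_0$ is a peripheral complex with $d(\pi_{Z_1}(Z_0),Y_1)>2D$, then $U'$ lies in a halfspace which meets $Z_1$ and misses $Z_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
First, (1) implies (2). More than $2D$ hyperplanes separate $\pi_{Z_1}(Z_0)$ from $Y_1$, and they all cross $Z_1$. One of them does not cross the subcomplex in (1), and it separates $Z_0$ from $U'$.

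We prove (1) by induction on the length. If the path stops at $Y_1$ there is nothing to prove, and if it stops at $Z_2$ we use $\pi_{Z_1}(Z_2)$. Otherwise $\pi_{Z_2}(Z_1)$ meets $Y_1$, so its distance from $Y_2$ exceeds $L-D>2D$. By (2) for a shorter path, the terms after $Z_2$ lie in a halfspace $A$ meeting $Z_2$ and missing $Z_1$. We use $\pi_{Z_1}(Z_2)\cup\pi_{Z_1}(A)$.
\end{proof}

\begin{lemma}\label{nearest}
Let $Y_1$ be a translate of $Y$ in $T$ nearest to the vertex $x$, and let $Y_1,Z,Y_2$ be a path in $T$ with $Y_2\ne Y_1$. Then $d(\pi_Z(x),Y_2)>3D$.
\end{lemma}
\begin{proof}
Suppose not. Of the hyperplanes crossing $Z$, at most $3D$ separate $x$ from $Y_2$, and more than $L-3D\ge3D$ separate $x$ from $Y_1$. Any other hyperplane separating $x$ from $Y_2$ bounds a halfspace $A\ni x$ missing $Z$. Then $\pi_Z(A)$ lies within $4D$ of $Y_2$, so $A$ misses $Y_1$. Therefore $d(x,Y_1)>d(x,Y_2)$, a contradiction.
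\end{proof}

\begin{proposition}\label{saturation}
The $L$--saturation $\chi$ has the following properties.
\begin{enumerate}
\item $\Sigma_T$ acts cocompactly on the convex hull of $U$, so $\chi$ has a convex carrier.
\item If $Z\notin T$, then $\chi$ avoids $Z$, and $\pi_Z(U\cup\{\chi\ne\chi(Z)\})$ has diameter at most $D_2:=3D_1+4D$. This bound is independent of $L$.
\item If $\chi_0$ separates $Z$ from $Z'$ and $Y\cap Z\cap Z'\ne\emptyset$, then $\chi$ separates $Z$ from $Z'$.
\item If a geodesic from $x$ to $y$ meets both $Y$ and another translate $Y'\in T$, then $d_Z(x,y)>L-2D$ for some $Z$ not avoided by $\chi_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $x\notin U$ lie in the hull, so that every halfspace containing $x$ meets $U$. Let $Y_1$ be nearest to $x$, let $Z$ be adjacent to $Y_1$, and let $A\ni x$ be a halfspace missing $Z$. Suppose $A$ meets a term of a path $Z,Y',\dots$ without backtracking. By Lemma \ref{branch}(1), $d(\pi_Z(x),Y')\le3D$, so $Y'=Y_1$ by Lemma \ref{nearest}. Since such an $A$ exists and meets $U$, we also get $d(\pi_Z(x),Y_1)\le3D$.

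Now let $A\ni x$ be a halfspace missing $Y_1$. It meets a term of some path $Y_1,Z,\dots$ without backtracking. By the previous paragraph it must meet $Z$, so it contains $\pi_Z(x)$, and $d(A,Y_1)\le3D$. Hence a nested chain of such halfspaces has at most $3D$ members. Any two of them are nested or have crossing hyperplanes, so $d(x,Y_1)\le3D\dim X$.

(2) and (3). Let $Z$ be any peripheral complex, let $x\in Z$, and let $Y_1$ be nearest to $x$. Suppose that $Z$ is not adjacent to $Y_1$. For a path $Y_1,Z_1,Y_2,\dots$ without backtracking, Lemma \ref{nearest} gives $d(\pi_{Z_1}(Z),Y_2)>2D$. By Lemma \ref{branch}(2), the terms after $Z_1$ lie in a halfspace meeting $Z_1$ and missing $Z$. It follows that every $Y'\ne Y_1$ in $T$ misses $Z$, that $Z\notin T$, and that $\pi_Z(U)$ lies within $2D$ of $\pi_Z(Y_1)$.

Normalize so that $\chi_{Y'}(Z)=0$ for all $Y'\in T$. For $Y'\ne Y_1$ the function $\chi_{Y'}$ vanishes on $Z$, so the sum $\sum\chi_{Y'}$ is finite at each vertex and represents $\chi$. Each set $\{\chi_{Y'}=1\}$ projects to within $D_1$ of $\pi_Z(Y')$. This proves (2). For (3), take $x\in Y\cap Z\cap Z'$ and $Y_1=Y$, and apply the above to both $Z$ and $Z'$. For $Y'\ne Y$ we have $\chi_{Y'}(Z)=\chi_{Y'}(x)=\chi_{Y'}(Z')$, so $\chi(Z)\ne\chi(Z')$.

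(4) Take a path $Y,Z,Y_2,\dots,Y'$ without backtracking. The projection of the geodesic to $Z$ meets $Y$, and by Lemma \ref{branch}(1) it comes within $2D$ of $Y_2$.
\end{proof}

\subsection{Proof of Theorem \ref{relcub}}

\noindent\textbf{Step 1: The complex.}
Take one hyperplane of $X$ from each orbit, and one wall from Lemma \ref{overlap} for each orbit of pairs of distinct intersecting peripheral complexes. Let $D_2$ be the largest of their constants in Proposition \ref{saturation}(2), and saturate them all with $L=D_2+6D$. Let $\mc W$ be the set of $G$--translates of the saturations, and $C$ the dual cube complex. By Lemma \ref{cocompact} and Proposition \ref{saturation}(1), $G$ acts cocompactly on $C$ with convex hyperplane stabilizers. Each vertex of $X$ determines a vertex of $C$.

\medskip\noindent\textbf{Step 2: Distinct $Z,Z'$ are separated by a wall in $\mc W$.}
We induct on $d(Z,Z')$. When it is $0$, use Proposition \ref{saturation}(3). Let it be positive.

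Suppose first that $d(\pi_{Z_1}(Z),\pi_{Z_1}(Z'))>D_2$ for some $Z_1\ne Z,Z'$. A halfspace containing $Z$ and missing $Z_1$ then misses $Z'$, and some hyperplane crossing $Z_1$ separates $Z$ from $Z'$. So $d(Z,Z_1)<d(Z,Z')$, and some $\chi\in\mc W$ separates $Z$ from $Z_1$. The set $U\cup\{\chi\ne\chi(Z_1)\}$ meets $Z$, so it misses $Z'$ by Proposition \ref{saturation}(2). Thus $Z'\notin T$ and $\chi(Z')=\chi(Z_1)\ne\chi(Z)$.

Otherwise, let $\chi\in\mc W$ be a saturation of a hyperplane $H$ lying between $Z$ and $Z'$. For $x\in Z$, $y\in Z'$ and any $Z_1$ crossed by $H$ we have $d_{Z_1}(x,y)\le D_2+2D$. By Proposition \ref{saturation}(4), $H$ is the only one of the hyperplanes making up $\chi$ which separates $x$ from $y$. As $x,y$ are arbitrary, none of these hyperplanes crosses $Z$ or $Z'$. So $Z,Z'\notin T$, and $\chi$ separates them.

\medskip\noindent\textbf{Step 3: The cores.}
Let $Q_Z\subset C$ be the intersection, over all $\chi\in\mc W$ avoiding $Z$, of the halfspaces corresponding to $\chi(Z)$. By Proposition \ref{saturation}(2),
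\begin{equation}\label{median}
\parbox{.8\textwidth}{if three vertices of $X$ have projections to $Z$ pairwise more than $D_2$ apart, then their median in $C$ lies in $Q_Z$.}
\end{equation}
So $Q_Z$ is nonempty. Only finitely many walls fail to avoid $Z$, since their carriers contain $Z$. So $Q_Z$ is finite. By Step 2 the $Q_Z$ are pairwise disjoint, and so $\Stab(Q_Z)=P_Z$.

Suppose $p\in P_Z$ fixes a vertex $v\notin Q_Z$. It permutes the finitely many walls $\chi$ which avoid $Z$ and have $v$ on the side opposite to $\chi(Z)$. So it preserves a nonempty bounded subset of $Z$, and $p=1$.

\medskip\noindent\textbf{Step 4: An element $g\neq1$ lying in no $P_Z$ fixes no vertex of $C$.}
Let $\gamma\subset X$ be a combinatorial axis for $g$ \cite{Hag23}. It suffices to show that $\gamma$ has unbounded image in $C$. Suppose $d_Z(x,y)\le D_2$ for all $x,y\in\gamma$ and all $Z$. By Proposition \ref{saturation}(4), each edge of $\gamma$ is the only edge of $\gamma$ across which some wall in $\mc W$ changes value, and we are done.

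Otherwise $d_Z(x,y)>D_2$ for some $Z$ and $x,y\in\gamma$. The complexes $g^iZ$ are distinct by malnormality. Given $n$, choose $x',y'\in\gamma$ so far out that $d_{g^iZ}(x',y')>D_2$ for $1\le i\le n$. By \eqref{median}, the interval from $x'$ to $y'$ in $C$ meets each of the $n$ disjoint sets $Q_{g^iZ}$. Its length is therefore at least $\log_2n$.

\medskip\noindent\textbf{Step 5: The subgroup $G'$.}
By separability, choose $G'\dotnorm G$ so that $G'\cap P_Z$ preserves each side of each wall not avoiding $Z$. Then $G'\cap P_Z$ fixes $Q_Z$ pointwise. Take as cores the $Q_Z$ and the remaining vertices, which have trivial stabilizer by Steps 3 and 4. Stabilizers of distinct cores intersect trivially and $G$ is torsion-free, so the action is cored and satisfies (1) and (2). If $h$ osculates a core $Q$, the set of $g$ such that $gh$ crosses $Q$ is a finite union of cosets of $\Stab(h)$ not containing $1$. There are finitely many orbits of pairs $(Q,h)$, so separability gives (3) after shrinking $G'$. We may shrink it further to be normal in the original group. \qed

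\section{Filling the relative cubulation}\label{s:filling}

We now prove Theorem \ref{filling}. The link argument is a simple case of the one used by Groves and Manning \cite{GM23}. Say that an edge \emph{leaves} a core if exactly one of its ends is in that core. Each condition below holds for all sufficiently small $\dot G\dotnorm G'$.

\subsection{Nonpositive curvature}
Let $v$ be a vertex of a core $Q$. In the link of $v$, the vertices coming from edges of $Q$ are fixed by $G'_Q$. The others span a graph $B_v$ on which $G'_Q$ acts freely with finite quotient. By residual finiteness we may require that nontrivial elements of $\dot G_Q$ move every vertex of $B_v$ a distance greater than $3$ in $B_v$. By separability we may also require that no element of $\dot G$ exchanges the sides of a hyperplane.

Consider the quotient of the link by a subgroup of $\dot G_Q$. A set of pairwise adjacent vertices lifts to such a set, uniquely up to the action. Indeed this holds for the part coming from $B_v$ by the distance condition, and a fixed vertex adjacent to one point of an orbit is adjacent to all of it. So the quotient is a flag complex. Hence the quotient of $C$ by any subgroup of $\dot G$ is nonpositively curved. Since $K$ is generated by elements fixing vertices, $K\backslash C$ is simply connected, and thus CAT(0).

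\subsection{Clean subgroups}
Let $Q$ range over orbit representatives of cores, and put $P=G'_Q$. Let $h,h'$ range over representatives of the finitely many $P$--orbits of hyperplanes touching $Q$. Let $\Theta$ be either of the sets
\[\{g\in G'\mid gh'=h\},\qquad\{g\in G'\mid gh'\text{ crosses }h\}.\]
By cocompactness $\Theta$ is a finite union of double cosets $\Stab(h)g\Stab(h')$. For a normal subgroup $G^*$, condition $(\star)$ amounts to the finitely many inclusions
\begin{equation}\label{theta}
P\cap G^*\Theta\subseteq G^*_Q(P\cap\Theta).
\end{equation}

Require that $\dot G$ misses each $\Theta$ not containing $1$. If $P$ is trivial, or if $h$ or $h'$ crosses $Q$, then $\Theta$ is invariant under multiplication by $P$ on one side. So either $P\subseteq\Theta$ or $P\cap\dot G\Theta=\emptyset$, and \eqref{theta} holds for every normal $G^*\le\dot G$.

If $h$ osculates $Q$, then $\Stab(h)$ meets every conjugate of $P$ trivially. Indeed $h$ crosses no translate $Q'$ of $Q$, by Theorem \ref{relcub}(3). An element of $G'_{Q'}$ preserving $h$ fixes the edge dual to $h$ nearest to a given vertex of $Q'$. It therefore fixes a vertex outside $Q'$, and is trivial.

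So when $P$ is nontrivial we can apply Theorem \ref{control} to $P\le G'$. We let $\mc S$ consist of the stabilizers of the chosen hyperplanes osculating $Q$ and those of the other chosen cores, and let $E$ contain representatives of the double cosets above. Require that $\dot G$ lies in each resulting subgroup. Given finite-index subgroups $N_Q$, let $G^*$ be the intersection of $\dot G$ with the groups $G_{N_Q}$. Parts (1) and (2) of Theorem \ref{control} give $G^*_Q=N_Q$. Part (3) gives the remaining cases of \eqref{theta}.

It remains to see that $G^*\backslash C$ is directly special. Its hyperplanes are two-sided. Let $e,f$ be edges at $v\in Q$ whose hyperplanes have equal (respectively crossing) images. By $(\star)$, after moving $f$ by an element of $G^*_Q$, which fixes $v$, the hyperplanes themselves are equal (respectively cross). Then $e=f$ (respectively $e$ and $f$ span a square). This rules out self-intersection, self-osculation and inter-osculation. \qed

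\section{Blowing up the cores}\label{s:blowup}

In this section we prove Theorem \ref{blowup}. Replace $\Gamma$ by a clean subgroup whose core stabilizers are compact special. By Remark \ref{cleanremark} there are still enough clean subgroups. The group $\Gamma$ is now torsion-free, since a finite subgroup stabilizes a cube.

\subsection{The blown-up graph}
Choose, equivariantly in $Q$, a CAT(0) cube complex $E_Q$ on which $\Gamma_Q$ acts freely with compact directly special quotient. The group $\Gamma_Q$ acts freely on the hyperplanes $h$ osculating $Q$, since an element preserving $h$ fixes an edge leaving $Q$. So we can equivariantly choose \emph{attaching points} $a_Q(h)\in E_Q^0$. If $e$ leaves $Q$ and is dual to $h$, we write $a_Q(e)=a_Q(h)$. By the Helly property, two crossing hyperplanes osculating $Q$ cross in a square meeting $Q$. By cocompactness their attaching points are therefore at most some fixed $\kappa$ apart.

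Let $\mc G$ be the union of the $1$--skeleta of the $Q\times E_Q$, together with an edge from $(v,a_Q(e))$ to $(v',a_{Q'}(e))$ for each edge $e$ of $C$ joining $v\in Q$ to $v'\in Q'\ne Q$. The group $\Gamma$ acts freely and cocompactly on this connected graph, which projects to $C$.

\begin{definition}
A pair $(\Sigma,Y)$ is \emph{tame} if $\Sigma\le\Gamma$ acts cocompactly on the convex subcomplex $Y\subset C$, and $\Sigma_Q$ is a convex subgroup of $\Gamma_Q$ for every core $Q$ meeting $Y$. For these $Q$ choose, $\Sigma$--equivariantly, $\Sigma_Q$--cocompact convex subcomplexes $F_Q\subset E_Q$ containing $a_Q(e)$ for every edge $e$ of $Y$ leaving $Q$. The corresponding \emph{lift} $Y^+\subset\mc G$ consists of the $1$--skeleta of the $(Y\cap Q)\times F_Q$ and the edges lying over the remaining edges of $Y$.
\end{definition}

Lifts are connected and $\Sigma$--cocompact, and the $F_Q$ may be enlarged at will.

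\begin{lemma}\label{helly}
Finitely many pairwise intersecting lifts $Y_i^+$ have a common vertex.
\end{lemma}
\begin{proof}
The $Y_i$ have a common vertex $v$, in a core $Q$. If $Y_i\cap Y_j\subset Q$, then $F_{i,Q}$ meets $F_{j,Q}$ because the lifts intersect. Otherwise the connected complex $Y_i\cap Y_j$ contains an edge leaving $Q$, and its attaching point lies in both. So the $F_{i,Q}$ have a common vertex $y$, and $(v,y)$ lies in every lift.
\end{proof}

\subsection{Double cosets}
We separate double cosets by filling, as is done for relatively hyperbolic groups in \cite{GM22}.

\begin{lemma}\label{doublecoset}
If $(\Sigma_1,Y_1)$ and $(\Sigma_2,Y_2)$ are tame and $Y_1\cap Y_2\ne\emptyset$, then $\Sigma_1\Sigma_2$ is separable in $\Gamma$.
\end{lemma}
\begin{proof}
Let $g\notin\Sigma_1\Sigma_2$. Let $u\in Y_1$ and $w\in gY_2$ be closest vertices, let $Y_3$ be the interval between them, and put $\Sigma_3=1$. Choose lifts $Y_i^+$ in which each $F_{i,Q}$ contains the $\kappa$--neighborhood of the attaching points of the edges of $Y_i$. Enlarge them so that $Y_1^+$ meets $Y_2^+$, and so that $Y_1^+$ meets $gY_2^+$ if $u=w$. Arrange also that $Y_1^+$ and $gY_2^+$ contain the attaching points of the edges of $Y_3$ which leave a core at $u$ and at $w$ respectively.

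There is a clean $\Gamma^*$ such that, for all $i,j$, all $\gamma\in\Gamma$ and all cores $Q$:
\begin{itemize}
\item[$(\dagger)$] if $n\in\Gamma^*_Q$ and $Y_i^+$ meets both $\gamma Y_j^+$ and $n\gamma Y_j^+$ over $Q$, then $n\gamma\in\Sigma_i\gamma\Sigma_j$.
\end{itemize}
Indeed, up to the actions of $\Sigma_i$ and $\Sigma_j$ there are finitely many relevant pairs $(Q,\gamma)$. For each, the set of $b\in\Gamma_Q$ such that $Y_i^+$ meets $b\gamma Y_j^+$ over $Q$ is a finite union of double cosets of the convex subgroups $(\Sigma_i)_Q$ and $(\gamma\Sigma_j\gamma^{-1})_Q$. By separability in $\Gamma_Q$, we can make $\Gamma^*_Q$ miss those which do not contain $1$.

Let $K^*$ be as in Remark \ref{cleanremark}, and use hats for images modulo $K^*$. Put $K_i=\Sigma_i\cap K^*$. We claim that $K_i\backslash Y_i\to\hat C$ is a local isometry. Let $e,f$ be edges of $Y_i$ at $v\in Q$, and suppose $nf$ equals $e$ or spans a square with $e$, where $n\in\Gamma^*_Q$. If one of $e,f$ lies in $Q$, it is fixed by $n$ and we may take $n=1$. Otherwise $na_Q(f)\in F_{i,Q}\cap nF_{i,Q}$, so $n\in K_i$ by $(\dagger)$. The claim follows from the convexity of $Y_i$.

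So $K_i\backslash Y_i$ embeds as a convex subcomplex $\hat Y_i$. Another application of $(\dagger)$ shows that $K_i\backslash Y_i^+$ embeds in $\hat{\mc G}$. Each core likewise embeds as a convex subcomplex of $\hat C$. The $\hat\Sigma_i$ are convex subgroups of the virtually special cubulated group $\hat\Gamma$, so $\hat\Sigma_1\hat\Sigma_2$ is separable. It now suffices to show $\hat g\notin\hat\Sigma_1\hat\Sigma_2$.

\emph{Case 1: $u\ne w$.} Then $Y_3\cap Y_1=\{u\}$. Suppose an edge $f$ of $Y_3$ at $u\in Q$ maps into $\hat Y_1$, so that $nf\subset Y_1$ for some $n\in\Gamma^*_Q$. Then $f$ leaves $Q$, and $F_{1,Q}$ contains both $a_Q(f)$ and $na_Q(f)$. By $(\dagger)$, $n\in\Sigma_1$ and so $f\subset Y_1$, which is false. Thus $\hat Y_3\cap\hat Y_1=\{\hat u\}$, and similarly $\hat Y_3\cap\hat g\hat Y_2=\{\hat w\}$. As $\hat u\ne\hat w$, the Helly property shows that $\hat Y_1$ misses $\hat g\hat Y_2$. Since $\hat Y_1$ meets $\hat Y_2$, we get $\hat g\notin\hat\Sigma_1\hat\Sigma_2$.

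\emph{Case 2: $u=w$.} Suppose $\hat g\in\hat\Sigma_1\hat\Sigma_2$. Changing $g$ within $\Sigma_1g\Sigma_2$, we may assume $g\in K^*$; still $Y_1^+$ meets $gY_2^+$. For a vertex $\hat x$ of $\hat Y_1^+\cap\hat Y_2^+$, choose preimages $x_i\in Y_i^+$, write $x_1=kx_2$ with $k\in K^*$, and put $\theta(\hat x)=\Sigma_1k\Sigma_2$. This is well defined because $x_i$ is unique up to $K_i$. It takes equal values at the ends of an edge of $\hat Y_1^+\cap\hat Y_2^+$.

It is also constant over each core $\hat Q$. Since $\hat Y_i\cap\hat Q$ is connected, the preimages $x_i$ of vertices over $\hat Q$ can all be chosen over a single core $Q_i$. The resulting elements $k$ lie in one coset $\Gamma^*_{Q_1}k$, and $(\dagger)$ applies. Now $\hat Y_1\cap\hat Y_2$ is connected, and each of its edges outside the cores lifts to $\hat Y_1^+\cap\hat Y_2^+$. So $\theta$ is constant. But it takes the values $\Sigma_1\Sigma_2$ and $\Sigma_1g\Sigma_2$, a contradiction.
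\end{proof}

\subsection{Extending hyperplanes}
The obstruction to extending a hyperplane of $E_Q$ across $\mc G$ is a $2$--cocycle, which we kill in a finite cover while controlling supports. This plays the role of the turns of Hsu and Wise \cite{HsuWise}.

\begin{lemma}\label{kill}
Let $M$ be a compact directly special cube complex, $\mc A$ a set of hyperplanes, and $\omega$ a $2$--cocycle supported on squares crossed by members of $\mc A$. In some finite cover, $\omega=\delta c$ with $c$ supported on edges dual to the preimage of $\mc A$.
\end{lemma}
\begin{proof}
Write $\mc A=\mc A_1\sqcup\dots\sqcup\mc A_n$, where no two members of any one $\mc A_i$ cross. We induct on $n$, the case $n=0$ being trivial. Cut the carriers of the members of $\mc A_n$ along the rest of $\mc A$, obtaining locally convex pieces $V\times[0,1]$. Since $\omega$ vanishes on $V\times\{0,1\}$, the function $e\mapsto\omega(e\times[0,1])$ is a $1$--cocycle on $V$. By separability, in some finite regular cover it is a coboundary $\delta u$ on every elevation of every $V$. Put $c(v\times[0,1])=u(v)$, and $c=0$ on other edges. Then $\omega+\delta c$ is supported on squares crossed by the preimage of $\mc A_1\cup\dots\cup\mc A_{n-1}$.
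\end{proof}

\begin{lemma}\label{extend}
Let $\fh$ be a hyperplane of $E_Q$. There is a wall $\chi_\fh$ of $\mc G$ whose value at $(v,y)\in Q\times E_Q$ records the side of $\fh$ containing $y$. It has a carrier $(\Sigma,Y^+)$, where $(\Sigma,Y)$ is tame, $Q\subset Y$, and $F_Q$ lies in a bounded neighborhood of $\fh$.
\end{lemma}
\begin{proof}
\emph{The carrier.} Let $F$ be a $\Stab(\fh)$--cocompact convex subcomplex of $E_Q$ containing the $2\kappa$--neighborhood of $N(\fh)$. Choose a clean $\Gamma^*$ so that every $n\in\Gamma^*_Q$ with $d(F,nF)\le\kappa$ preserves $\fh$. Let $\Pi$ be the $\Gamma^*$--orbit of the pair $(Q,\fh)$. Each $\pi=(Q',\fh')\in\Pi$ has a translate $F_\pi\subset E_{Q'}$ of $F$.

Let $\mc A$ consist of the $\Gamma^*$--translates of those $h$ osculating $Q$ for which $a_Q(h)$ is within $\kappa$ of $N(\fh)$. Let $\mc B$ consist of the $\Gamma^*$--translates of those for which $a_Q(h)\notin\Gamma^*_QF$. By $(\star)$, no member of $\mc A\cup\mc B$ crosses $Q$, and no member of $\mc A$ equals or crosses a member of $\mc B$.

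Delete from $C$ all cubes crossed by members of $\mc B$. Suppose a remaining cube meets $Q'\in\Gamma^*Q$ without lying in it. Its hyperplanes osculating $Q'$ cross one another, so their attaching points lie in a single $F_\pi$. Replace each $Q'\in\Gamma^*Q$ by disjoint copies, one for each $\pi=(Q',\fh')$, and attach each such cube to the corresponding copy. The resulting complex $C_1$ has a cocompact $\Gamma^*$--action. Each of its links is a full subcomplex of a link of $C$, so $C_1\to C$ is a local isometry.

Let $Y$ be the component of $C_1$ containing the copy $(Q,\fh)$, and $\Sigma$ its stabilizer in $\Gamma^*$. Then $Y$ embeds in $C$ as a convex subcomplex. In particular it contains at most one copy of each $Q'$; let $\Pi_Y$ be the set of copies it contains. For $\pi=(Q',\fh')\in\Pi_Y$, the group $\Sigma_{Q'}$ is the stabilizer of $\fh'$ in $\Gamma^*_{Q'}$, and we put $F_{Q'}=F_\pi$. For any other core $Q''$ meeting $Y$ we have $\Sigma_{Q''}=\Gamma^*_{Q''}$, and we put $F_{Q''}=E_{Q''}$. So $(\Sigma,Y)$ is tame, and we have defined $Y^+$. No cube crossed by a member of $\mc A$ was deleted, so a member of $\mc A$ which crosses $Y$ has its whole carrier in $Y$.

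\emph{The wall.} For $\pi=(Q',\fh')\in\Pi$, let $\sigma_\pi\co E_{Q'}^0\to\bZ/2$ be the indicator of a side of $\fh'$. Define a $1$--cochain on $C$ by $b_\pi(e)=\sigma_\pi(a_{Q'}(e))$ if $e$ leaves $Q'$, and $b_\pi(e)=0$ otherwise. Changing the side adds $\delta1_{Q'}$ to $b_\pi$, so $\delta b_\pi$ depends only on $\pi$. It is supported on squares with a corner in $Q'$ whose two attaching points are separated by $\fh'$. Both hyperplanes of such a square lie in $\mc A$, and in $C_1$ the square is attached to the copy $\pi$.

Thus $\omega=\sum_{\pi\in\Pi}\delta b_\pi$ is a $\Gamma^*$--invariant $2$--cocycle. Apply Lemma \ref{kill} in $\Gamma^*\backslash C$ and pull back to $C$. We get a $1$--cochain $c$, invariant under some $\Gamma^{**}\dotsub\Gamma^*$ and supported on edges dual to $\mc A$, with $\delta c=\omega$. Let $c_Y$ equal $c$ on $Y$ and $0$ elsewhere. Then
\[\delta c_Y=\sum_{\pi\in\Pi_Y}\delta b_\pi,\]
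because both sides equal $\omega$ on the squares of $Y$ and vanish on all other squares. As $C$ is simply connected, $c_Y+\sum_{\Pi_Y}b_\pi=\delta\chi_0$ for some $\chi_0\co C^0\to\bZ/2$.

Define $\chi_\fh(v,y)=\chi_0(v)+\sigma_\pi(y)$ if $v$ lies in the core of some $\pi\in\Pi_Y$, and $\chi_\fh(v,y)=\chi_0(v)$ otherwise. On an edge of $\mc G$ lying over an edge $e$ of $C$ we have $\delta\chi_\fh=c_Y(e)$, which is zero if $e$ lies in $\Gamma^*Q$. Among the other edges, $\delta\chi_\fh$ is nonzero exactly on those dual to $\fh'$ in $Q'\times E_{Q'}$, for $(Q',\fh')\in\Pi_Y$. So $\delta\chi_\fh$ is supported in $Y^+$ and is invariant under $\Sigma\cap\Gamma^{**}$. Replace $\Sigma$ by this finite-index subgroup.
\end{proof}

\subsection{Proof of Theorem \ref{blowup}}
A hyperplane $h$ of $C$ pulls back to a wall of $\mc G$. For a core $Q$ touched by $h$, the group $\Stab(h)_Q$ is $\Gamma_Q$ if $h$ crosses $Q$, and is trivial otherwise. So $(\Stab(h),N(h))$ is tame, and a lift with $F_Q=E_Q$ in the first case carries this wall. Take these walls, together with the walls $\chi_\fh$, for orbit representatives $h$ and $(Q,\fh)$. Let $X'$ be the cube complex dual to all their translates. By Lemmas \ref{cocompact} and \ref{helly}, $\Gamma$ acts cocompactly on $X'$.

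To see that the action is proper, suppose that $n$ walls separate vertices $x,y$ of $\mc G$. A geodesic $\gamma$ between their images in $C$ has length at most $n$, and meets each core in a subpath. Lift it to a path from $x$ to $y$ by inserting, for each core $Q$ it meets, a geodesic $[a,b]\subset E_Q$ from the point of entry to the point of exit.

Let $\fh$ separate $a$ from $b$, and let $\chi_\fh$ be a corresponding wall of our family, with carrier $Y^+$. For all but a uniformly bounded number of such $\fh$, the set $F_Q$ contains neither $a$ nor $b$. In that case $Y$ contains neither of the edges by which $\gamma$ enters and leaves $Q$, so $Y\cap\gamma\subset Q$ by convexity. Then $\chi_\fh$ changes value exactly once along the lifted path, at the edge dual to $\fh$. These walls are therefore distinct and separate $x$ from $y$. So $d(a,b)$, and hence $d_{\mc G}(x,y)$, is bounded in terms of $n$.

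Thus $\Gamma$ acts properly, and so freely, on $X'$. Each hyperplane stabilizer contains the group $\Sigma$ of its carrier with finite index, and $\Sigma=\Sigma\Sigma$ is separable by Lemma \ref{doublecoset}. Crossing walls have intersecting carriers, so the product of their stabilizers is a finite union of two-sided translates of a separable set $\Sigma_1\Sigma_2$. By Theorem \ref{sep}(2), the action is virtually special. \qed

\section{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a compact special $G_0\dotnorm G$. By (H1), the nontrivial subgroups $G_0\cap gP_ig^{-1}$ are the $G_0$--conjugates of a finite malnormal collection of convex subgroups. Theorem \ref{relcub} gives a cored action of some $G'\dotsub G_0$ on a complex $C$, and we shrink $G'$ to be normal in $G$. Theorem \ref{filling} then gives $\dot G$. We shrink it to be normal in $G$ and to miss the finite set in (H2). Put $\dot P_i=P_i\cap\dot G$, which is trivial if $P_i$ is finite.

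Let $N_i\lhd P_i$ with $N_i\le\dot P_i$. By (H2), the $P_i/N_i$ are hyperbolically embedded subgroups of $\bar G$. So they are residually finite if $\bar G$ is. If $\bar G$ is virtually compact special, then by (H1) each has a finite-index subgroup which is convex in a compact special group, and hence is compact special. This proves the two ``only if'' statements.

Conversely, suppose each $P_i/N_i$ is residually finite. For a core with nontrivial stabilizer $G'\cap gP_ig^{-1}$, put $N_Q=gN_ig^{-1}$; this is well defined by almost malnormality. For the other cores put $N_Q=1$. The group $K$ generated by the $N_Q$ is the kernel of $G\to\bar G$. So $\Gamma=G'/K$ has finite index in $\bar G$, and it acts on the CAT(0) cube complex $K\backslash C$.

Each $N_Q$ is an intersection of finite-index subgroups of $G'_Q$. Given finitely many finite-index subgroups of the $G'_Q$ containing the $N_Q$, we can choose inside them an equivariant family of finite-index subgroups $N'_Q$ with $N_Q\le N'_Q\le\dot G_Q$. Theorem \ref{filling} gives a clean $G^*$ with $G^*_Q=N'_Q$, and $G^*$ contains $K$. It follows that $K\cap G'_Q=N_Q$. The cores embed in $K\backslash C$ as convex subcomplexes, so the action of $\Gamma$ is cored, with core stabilizers $G'_Q/N_Q$. Each $G^*/K$ is clean: its quotient complex is $G^*\backslash C$, and $(\star)$ follows by lifting the two hyperplanes to hyperplanes touching one core of $C$. So there are enough clean subgroups.

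If the $P_i/N_i$ are virtually compact special, Theorem \ref{blowup} now shows that $\Gamma$, and hence $\bar G$, is virtually compact special. This proves (1).

For (2), let $1\ne\gamma\in\Gamma$. If $\gamma$ fixes a vertex, it lies in a core stabilizer, and so outside some clean subgroup. Otherwise let $I$ be the interval from a vertex $v$ to $\gamma v$. An edge leaving a core lies in finitely many squares. So for each core $Q$ meeting $I$, only finitely many elements of $\Gamma_Q$ take an edge of $I$ leaving $Q$ to an edge which equals, or spans a square with, an edge of $I$ leaving $Q$. Choose a clean $\Gamma^*$ containing none of these elements except $1$. Then $I$ maps by a local isometry, hence injectively, to the quotient by $K^*$. So $\gamma$ survives in the residually finite group $\Gamma/K^*$. Thus $\Gamma$ and $\bar G$ are residually finite.
\end{proof}

\section{A malnormal combination theorem}\label{s:comb}

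For hyperbolic groups the following result is due to Hsu--Wise and Haglund--Wise; see \cite[Section 6]{AGM}, where it is an ingredient of the MSQT. Here it is a consequence of the same three theorems. The two cubulations which an edge group inherits from its vertex groups need not be related.

\begin{theorem}\label{combination}
Let $G$ be the fundamental group of a finite graph of groups with virtually compact special vertex groups. Suppose that in each vertex group the incident edge groups, one for each end of an edge, form a hyperbolically embedded collection. Then $G$ is virtually compact special.
\end{theorem}
\begin{proof}
For each vertex $v$, take $G'_v$, $C_v$ and $\dot G_v$ as in the first paragraph of Section \ref{s:main}. For each edge $e$, choose $N_e\dotnorm G_e$ contained in the groups $\dot G_v$ at both ends. Theorem \ref{filling} gives clean subgroups $G^*_v\le G'_v$ with $G^*_v\cap G_e=N_e$. Passing to the normal core in $G_v$ does not change the core stabilizers, so by Remark \ref{cleanremark} we may assume $G^*_v\lhd G_v$. Then $G$ maps onto the virtually free fundamental group of a graph of finite groups $G_v/G^*_v$ and $G_e/N_e$. So some $G^*\dotnorm G$ satisfies $G^*\cap G_v=G^*_v$ for all $v$ and preserves the bipartition of the Bass--Serre tree.

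Fix one such subgroup and call it $\Gamma$. For each vertex $w$ of the tree, $\Gamma_w$ acts on a copy $C_w$ of some $C_v$. The cores of $C_w$ with nontrivial stabilizer correspond to the edges at $w$ with nontrivial stabilizer. For each edge $ww'$ of the tree, join $C_w$ to $C_{w'}$ equivariantly by a path of length two. If the edge has nontrivial stabilizer, let the path end in the two corresponding cores, and merge them with the path into one core. Otherwise make its midpoint a core. This gives a cored action of $\Gamma$ on a CAT(0) cube complex. Its core stabilizers are convex in the vertex groups, so they are compact special.

Now choose smaller subgroups $N_e$, obtaining a new $G^*$. By Remark \ref{cleanremark}, $G^*\cap\Gamma$ meets each $\Gamma_w$ in a clean subgroup. Its quotient complex consists of directly special complexes joined by paths, so is directly special. To check $(\star)$, let $h,h'$ touch a core, and suppose $gh'$ equals or crosses $h$. If they are hyperplanes of $C_w$ and $C_{w'}$, then $w=w'$ by the bipartition, $g\in\Gamma_w$, and $(\star)$ for $C_w$ applies. If they are dual to new edges, then $g$ preserves the core, because it takes midpoints of new paths to midpoints. So there are enough clean subgroups, and Theorem \ref{blowup} applies.
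\end{proof}

\end{document}
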